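\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\NN{{\mathbb N}}
\def\ee{{\mathrm e}}

\begin{document}
\title[Loose Hamiltonicity in random and perturbed hypergraphs]{Loose Hamiltonicity in random and randomly perturbed hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge 3$ we prove that, with high probability, the random $k$-uniform hypergraph process on $n\in(k-1)\mathbb N$ vertices has a loose Hamiltonian cycle as soon as it has no isolated vertex. We also show that $\frac nk\log\frac1\alpha+O(n)$ random edges create a loose Hamiltonian cycle in any $k$-uniform hypergraph of minimum vertex degree $\alpha\binom{n-1}{k-1}$, whenever $\alpha n\to\infty$. This is best possible up to the $O(n)$ term. Both results follow from a criterion for loose Hamiltonicity that holds for an arbitrary host hypergraph, once the average degree of the random edges exceeds a constant depending only on~$k$.
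\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hamiltonian cycles in random and perturbed graphs}
In a random graph, the only likely obstacles to a Hamiltonian cycle are the vertices of small degree. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and Bollob\'as~\cite{Bol} proved that the random graph process becomes Hamiltonian at the moment its minimum degree reaches two, \emph{asymptotically almost surely} (a.a.s.), that is, with probability tending to~$1$. The same principle governs much sparser graphs. If the average degree is a large constant, then the length of a longest cycle is decided near the vertices of small degree, as shown by Frieze~\cite{Fr86} and, more precisely, by Anastos and Frieze~\cite{AF}.

Bohman, Frieze and Martin~\cite{BFM} observed that a deterministic graph can take care of these vertices: a graph of minimum degree $\alpha n$ a.a.s.\ becomes Hamiltonian when $O_\alpha(n)$ random edges are added. For $\alpha\to0$ and $\alpha n\to\infty$, Ma and Yan~\cite{MY}, improving on~\cite{HMMMP}, showed that the right number of random edges is $(1+o(1))\frac n2\log\frac1\alpha$.

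\subsection{Uniform hypergraphs}
Let $k\ge3$. An \emph{$\ell$-cycle} is a $k$-uniform hypergraph (a \emph{$k$-graph}) whose edges are intervals in a cyclic order of its vertices, with successive edges overlapping in $\ell$ vertices. A $1$-cycle is called \emph{loose}. A $k$-graph is \emph{loose Hamiltonian} if it has a spanning loose cycle; its order must then be a multiple of $k-1$. We write $\delta_1(H)$ for the minimum vertex degree of $H$. It is convenient to parametrize the binomial random $k$-graph on $V=[n]$ by its expected degree, so we put
\[
\GG_d:=\GG^{(k)}(n,p),\qquad\text{where } p=d\Big/\binom{n-1}{k-1}.
\]
Thus $\GG_d$ has $dn/k$ edges on average.

For $\ell\ge2$, Narayanan and Schacht~\cite{NS} located the sharp threshold for Hamiltonian $\ell$-cycles by the second moment method. Loose cycles behave differently, since their threshold is driven by isolated vertices. In this respect they resemble perfect matchings, for which the threshold was found by Johansson, Kahn and Vu~\cite{JKV} and the hitting time by Kahn~\cite{Kahn1,Kahn2}. The threshold for loose Hamiltonicity has order $d=\log n$ by work of Frieze~\cite{Fr10}, Dudek and Frieze~\cite{DF} and Dudek, Frieze, Loh and Speiss~\cite{DFLS}; see also~\cite{FKNP}. Frieze and P\'erez-Gim\'enez~\cite{FP} adapted Kahn's argument to show that $d=(1+\epsilon)\log n$ suffices. Very recently, Le\'on and Liu~\cite{LL} obtained the hitting time for $k=3$.

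Randomly perturbed $k$-graphs were studied by Krivelevich, Kwan and Sudakov~\cite{KKS} and by McDowell and Mycroft~\cite{MM}. Han and Zhao~\cite{HZ} then treated every $\ell$ under a vertex degree condition. For loose cycles their result is the following.

\begin{thm}[\cite{HZ}]\label{thm:HZ}
For $k\ge3$ and $\alpha>0$ there is $C=C(k,\alpha)$ such that, if $H$ is a $k$-graph on $n\in(k-1)\NN$ vertices with $\delta_1(H)\ge\alpha n^{k-1}$ and $p\ge Cn^{-(k-1)}$, then $H\cup\GG^{(k)}(n,p)$ is a.a.s.\ loose Hamiltonian.
\end{thm}

This leaves open how many random edges are really needed, and how the answer passes from order $n$ to order $n\log n$ as the host gets sparser. We answer these questions for all densities of the host. Our first result concerns the empty host. The \emph{random $k$-graph process} adds the $k$-subsets of $V$ one at a time in a uniformly random order.

\begin{thm}\label{thm:hit}
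Let $k\ge3$ and $n\in(k-1)\NN$. A.a.s.\ the first $k$-graph of the random $k$-graph process that has no isolated vertex is loose Hamiltonian.
\end{thm}

In particular, for fixed $x$, the probability that $\GG_{\log n+x}$ is loose Hamiltonian tends to $\exp(-\ee^{-x})$.

\begin{thm}\label{thm:pert}
For every $k\ge3$ there is $c>0$ such that the following holds for $n\in(k-1)\NN$ and $\alpha=\alpha(n)\le1$ with $\alpha n\to\infty$. If $H$ is a $k$-graph on $V$ with $\delta_1(H)\ge\alpha\binom{n-1}{k-1}$ and
\[
d\ge\log(1/\alpha)+c,
\]
then $H\cup\GG_d$ is a.a.s.\ loose Hamiltonian.
\end{thm}

Only the additive constant can be improved. Let $H_0$ consist of all $k$-sets that meet a fixed set of $\lceil\alpha n\rceil$ vertices, so that $\delta_1(H_0)\ge\alpha\binom{n-1}{k-1}$. A loose cycle has at most $2\lceil\alpha n\rceil$ edges in $H_0$. Hence, if $H_0\cup\GG_d$ is loose Hamiltonian, then $\GG_d$ has at most $2k\lceil\alpha n\rceil$ isolated vertices. This a.a.s.\ fails for $d\le\log(1/\alpha)-\log(3k)$. It follows that the best constant in Theorem~\ref{thm:HZ} is
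\[
C(k,\alpha)=(k-1)!\log(1/\alpha)+O_k(1).
\]
When $\alpha n$ is bounded, the same example and Theorem~\ref{thm:hit} show that the transition takes place at $d=\log n+O(1)$.

We also obtain a hypergraph version of Frieze's theorem on longest cycles. Upper bounds for this problem were given by Cooley, Kang and Zalla~\cite{CKZ}.

\begin{thm}\label{thm:long}
For every $k\ge3$ there is $d_0$ such that, for $d_0\le d\le\log^2n$, a.a.s.\ $\GG_d$ has a loose cycle that misses at most $2\ee^{-1.8d}n+k-2$ of the non-isolated vertices.
\end{thm}

So for a large constant $d$, a longest loose cycle misses $(1+o_d(1))\ee^{-d}n$ vertices.

These three theorems are consequences of our main result, for which we need a few definitions. An \emph{arc} is an ordered $k$-tuple $e=(e^1,\dots,e^k)$ of distinct vertices, with \emph{tail} $e^1$ and \emph{head} $e^k$. It lies in a $k$-graph if its underlying set is an edge. A \emph{path} is a nonempty sequence of arcs in which the head of each arc is the tail of the next and no other vertices coincide. The first tail and the last head are the \emph{first} and \emph{last} vertex of the path, and all its other vertices are \emph{inner}. A \emph{linear forest} $F$ is the set of arcs of a possibly empty family of vertex-disjoint paths, and $I(F)$ is its set of inner vertices.

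Let $G$ be a $k$-graph and let $F$ be a linear forest with $V(F)\subseteq V(G)$, not necessarily lying in $G$. An edge $e\ni v$ of $G$ is \emph{free at $v$} if $e\cap V(F)\subseteq\{v\}$. We call $F$ \emph{$D$-safe in $G$} if at least $D$ edges are free at each vertex of $V(G)\setminus I(F)$.

\begin{thm}\label{main}
For $k\ge3$ let $D=(10k)^4$ and $a=50k$. There is $d_0=d_0(k)$ with the following property. Let $d_0\le d\le\log^2n$, let $G=\GG_d$, and let $\cH$ be a fixed family of at most $\exp(n/d^a)$ $k$-graphs on $V$. Then a.a.s., for all $H\in\cH$ and all $V'\subseteq V$ with $|V'|\in(k-1)\NN$ and $|V\setminus V'|\le n/d^{a+1}$, the following are equivalent.
\begin{enumerate}
\item[(i)] $(H\cup G)[V']$ is loose Hamiltonian.
\item[(ii)] $(H\cup G)[V']$ contains a linear forest on at most $n/d^a$ vertices that is $D$-safe in $G[V']$.
\end{enumerate}
\end{thm}

No assumption is made on $H$. Whatever the host, Hamiltonicity reduces to covering the few vertices of small random degree without creating new ones.

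\subsection{Proof ideas}
Two standard tools are missing in our setting. P\'osa rotations have no counterpart for loose paths, and a sparse random $k$-graph is locally a tree, so it offers no supply of absorbers of bounded size. We do not use the entropy method of~\cite{JKV,Kahn1,Kahn2} or any theorem on perfect matchings either.

We start from a Hamiltonian cycle of the complete $k$-graph that contains the given forest and lies in $H\cup G$ apart from a small proportion of its arcs, which we call \emph{gaps}. It is supplied by the fragmentation argument of Park and Pham~\cite{PP}, which builds on~\cite{FKNP}. We then remove the gaps one by one, while adding random arcs in small batches. There are three ingredients.
\begin{itemize}
\item A \emph{flexibility lemma} shows that at many times the cycle can be rerouted through a positive proportion of all $k$-sets of arcs. We prove it by exposing the batches both forwards and backwards.
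\item An \emph{exchange} replaces one gap and $k$ such arcs by $k+1$ arcs of $G$. At a flexible time, an exchange is very likely to be available.
\item A \emph{covering lemma} deals with the rare failures, and with vertices that are running out of free edges, at the cost of a bounded number of new gaps each.
\end{itemize}
The flexibility lemma concerns a sequence of constraints fixed in advance, whereas our constraints depend on $G$. The main point is that its error probability is $\ee^{-\Omega(n)}$, while the whole run can be reconstructed from a small set of edges and a small amount of further information. We can therefore take a union bound over all runs.

Exposing a sample of edges in two orders is an idea found in Kahn's work~\cite{Kahn1}. The exchange is modelled on the usual absorbers for hypergraph matchings (see~\cite{HPS}), the counting of runs is in the spirit of Moser and Tardos~\cite{MT}, and safe forests play a role similar to that of the peeling process in~\cite{AF}.

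Section~\ref{sec:random} contains the probabilistic lemmas and Section~\ref{sec:lemmas} the deterministic ones. We prove Theorem~\ref{main} in Section~\ref{sec:main} and deduce the other theorems in Section~\ref{sec:cor}.

\medskip
\noindent\textbf{Notation.}
From now on $k\ge3$ is fixed, $D=(10k)^4$ and $a=50k$. Implicit constants depend only on $k$. We assume that $d_0\le d\le\log^2n$, where $d_0$ is large in terms of $k$, and that $n$ is large. Logarithms are natural unless a base is shown.

A \emph{cycle} is a loose cycle regarded as a set of arcs, the head of each being the tail of the next. These heads are its \emph{joints}. If $Q$ is a linear forest contained in a Hamiltonian cycle $C$ on a set $V'$, then
\begin{equation}\label{eq:inner}
I(Q)=V'\setminus V(C\setminus Q).
\end{equation}
A \emph{$\pi$-random set of arcs} contains each arc on $V$ independently with probability $\pi$.

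\section{Subgraphs of sparse random hypergraphs}\label{sec:random}

Call a vertex set \emph{small} if it has at most $n/d^{48k}$ elements, and put $\eta=1/(8k)$. A $k$-graph $G$ on $V$ is \emph{locally sparse} if every small set $Z$ satisfies
\begin{equation}\label{eq:sparse}
\sum_{e\in E(G)}\max\{|e\cap Z|-1,0\}\le(1+\eta)|Z|.
\end{equation}
Taking $|Z|=2$, we see that in such a $k$-graph two vertices lie in at most two common edges.

\begin{lemma}\label{lm:sparse}
A.a.s.\ $\GG_d$ is locally sparse.
\end{lemma}

\begin{proof}
Fix a small set $Z$ of size $z=\xi n\ge1$, let $\Sigma$ be the sum in~\eqref{eq:sparse}, and let $\lambda=1/(k^{k+1}d\xi)\ge1$. Since $p\le k^kd/n^{k-1}$,
\[
\EE\lambda^\Sigma\le\exp\Big(\sum_{j=2}^kpz^jn^{k-j}\lambda^{j-1}\Big)\le\exp\Big(k^kdz\sum_{j=2}^k(\xi\lambda)^{j-1}\Big)\le\ee^z.
\]
By Markov's inequality, the probability that some set of size $z$ violates~\eqref{eq:sparse} is at most
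\[
(\ee/\xi)^z\,\ee^z\lambda^{-(1+\eta)z}\le(d^3\xi^\eta)^z\le\xi^{\eta z/2},
\]
where we used $\xi^{\eta/2}\le d^{-3}$. The last bound is at most $n^{-\eta z/4}$ for $z\le\sqrt n$ and at most $d^{-3z}$ in general, so its sum over $z$ is $o(1)$.
\end{proof}

Give the $k$-subsets of $V$ independent uniform labels in $[0,1]$, and use these to couple $G=\GG_d$ and $G^+=\GG_{2d}$ so that $G\subseteq G^+$. Let $L$ be the set of vertices of degree less than $3D$ in $G$, and let $L_0\subseteq L$ be the set of isolated vertices of $G$. Let $L_1$ be the set of vertices of $L$ that are within distance $4$ in $G^+$ of another vertex of $L$. We use the standard fact that a.a.s.\ $|L_0|=(1+o(1))\ee^{-d}n$ whenever $\ee^{-d}n\to\infty$.

\begin{lemma}\label{lm:low}
A.a.s.\ $|L|\le\ee^{-0.9d}n$ and $|L_1|\le\ee^{-1.8d}n$.
\end{lemma}

\begin{proof}
We have $\EE|L|\le d^{O(1)}\ee^{-d}n\le\ee^{-0.95d}n$. Two vertices at distance $j\le4$ are joined by distinct vertices $x_0,\dots,x_j$ and distinct edges $e_i\supseteq\{x_{i-1},x_i\}$ of $G^+$. The expected number of such configurations is $O(d^4n)$. If $x_0,x_j\in L$, then fewer than $6D$ of the other $(2-o(1))\binom{n-1}{k-1}$ $k$-sets meeting $\{x_0,x_j\}$ are edges of $G$. Hence $\EE|L_1|\le d^{O(1)}\ee^{-(2-o(1))d}n\le\ee^{-1.9d}n$.

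By passing to subsequences, we may assume that $d$ tends to infinity or is bounded. In the first case Markov's inequality finishes the proof. In the second, membership of a vertex in $L$ or $L_1$ is determined by its ball of radius $5$ in $G^+$, with the edges of $G$ marked. The balls around two given vertices are asymptotically independent. So both variances are $o(n^2)$, and Chebyshev's inequality applies.
\end{proof}

The next lemma comes from stopping the argument of Park and Pham~\cite{PP} early. We include the short proof.

\begin{lemma}\label{lm:almost}
There is $K=K(k)$ such that, if $\sqrt n\le t\le n/2$ and $\pi\ge K\log(n/t)/n^{k-1}$, then a $\pi$-random set of arcs a.a.s.\ contains a linear forest with at least $n/(k-1)-t$ arcs.
\end{lemma}

\begin{proof}
Let $m=\lfloor n/(k-1)\rfloor$, $n'=(k-1)m$ and $q=\ee^k/(n')^{k-1}$. Let $\cA_0$ be the family of Hamiltonian cycles on $[n']$, and generate $C\in\cA_0$ from a uniformly random ordering of $[n']$. A linear forest with $u$ arcs and $c\le u$ paths is contained in $C$ with probability at most $m^c(\ee/n')^{(k-1)u+c}\le q^u$. A given Hamiltonian cycle equals $C$ with probability $m/n'!\le q^m$. Thus
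\begin{equation}\label{eq:spread}
\PP(R\subseteq C)\le q^{|R|}\quad\text{for every set $R$ of arcs.}
\end{equation}

Put $r_j=2^{-j}n$. Given a family $\cA_j$ of sets of at most $r_j$ arcs, take a new $16q$-random set $W_j$. For each $P\in\cA_j$ choose, by a fixed rule, a smallest set of the form $P'\setminus W_j$ with $P'\in\cA_j$ and $P'\subseteq P\cup W_j$. The chosen set is a subset of $P$. Let $\cU_j$ consist of the chosen sets of size greater than $r_j/2$, and let $\cA_{j+1}$ consist of the others.

Consider a value $W$ of $W_j$ and a set $R$ in the resulting family $\cU_j$, and put $Z=W\cup R$. Then
\[
\PP(W_j=W)\,q^{|R|}\le16^{-r_j/2}\,\PP(W_j=Z).
\]
The set $Z$ contains a member of $\cA_j$, and by the minimality of $R$ every such member contains $R$. So each $Z$ arises from at most $2^{r_j}$ pairs $(W,R)$, and
\[
\EE\sum_{R\in\cU_j}q^{|R|}\le2^{-r_j}.
\]

Let $h=\lceil\log_2(2n/t)\rceil$. Then a.a.s.\ $\sum_{j<h}\sum_{R\in\cU_j}q^{|R|}<1$. In this case, by~\eqref{eq:spread}, some cycle in $\cA_0$ contains no member of $\bigcup_{j<h}\cU_j$. It must then contain a member of $\cA_h$, so $\cA_h\ne\emptyset$. By induction, the union of any member of $\cA_h$ with $\bigcup_{j<h}W_j$ contains a cycle of $\cA_0$. This cycle has at most $r_h\le t/2$ arcs outside $\bigcup_{j<h}W_j$. Since $16qh\le\pi$ for a suitable $K$, the lemma follows.
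\end{proof}

We now come to the flexibility lemma. Let $\gamma=(8k^2)^{-k}/24$. Let $B_1,\dots,B_{2n}$ be independent $\pi$-random sets of arcs, and write $B_{<i}=\bigcup_{j<i}B_j$. For a family $\cC$ of sets of arcs, a set $K$ of $k$ arcs \emph{completes $\cC$ at time $i$} if
\[
K\subseteq P\subseteq B_{<i}\cup K\quad\text{for some }P\in\cC.
\]
We say that $\cC$ is \emph{flexible at time $i$} if there are at least $\gamma\pi^{-k}$ such sets $K$.

\begin{lemma}\label{lm:flex}
For $n<i\le2n$, let $\cC_i$ be a fixed family of sets of arcs, each of size between $n/(2k)$ and $n$. Let $\cB$ be the event that
\begin{itemize}
\item for every $i$, some member of $\cC_i$ is contained in $B_{<i}$, and
\item $\cC_i$ is flexible at time $i$ for fewer than $\gamma n$ values of $i$.
\end{itemize}
Then $\PP(\cB)\le2\ee^{-\gamma n/3}$. The same bound holds if, for each of at most $n/(4k)$ given arcs, we condition on which of the sets $B_j$ contain it.
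\end{lemma}

\begin{proof}
We work in the conditioned space, and call the given arcs \emph{fixed} and all other arcs \emph{random}. Let $\xi_i$ be the indicator of the event that some $k$ random arcs of $B_i$ complete $\cC_i$ at time $i$.

First expose the sets forwards. The sets $B_1,\dots,B_{i-1}$ determine whether $\cC_i$ is flexible at time $i$. If it is not, then $\xi_i=1$ with conditional probability at most $\gamma$. So the sum of $\xi_i$ over the times that are not flexible is stochastically dominated by $\mathrm{Bin}(n,\gamma)$. By Chernoff's inequality, it exceeds $2\gamma n$ with probability at most $\ee^{-\gamma n/3}$.

Now expose the sets backwards. For a random arc $e$ let $N_i(e)=\{j\le i:e\in B_j\}$. Let $\cR_i$ be the $\sigma$-algebra generated by $B_{i+1},\dots,B_{2n}$ and all the numbers $|N_i(e)|$. Then $\cR_i\subseteq\cR_{i-1}$, and $\xi_i$ is $\cR_{i-1}$-measurable. Given $\cR_i$, the sets $N_i(e)$ are independent uniformly random subsets of $[i]$ of prescribed sizes.

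Let $\cE_i\in\cR_i$ be the event that some $P\in\cC_i$ has all its fixed arcs in $B_{<i}$ and all its random arcs in $B_{<i}\cup B_i$. Condition on $\cR_i$, suppose that $\cE_i$ holds, and choose such a set $P$. It has $M$ random arcs, where $n/(4k)\le M\le n$. For each of them select a uniformly random element of $N_i(e)$. The selected elements are independent and uniform in $[i]$. If exactly $k$ of them equal $i$, then $\xi_i=1$. This happens with probability
\[
\binom Mk i^{-k}\Big(1-\frac1i\Big)^{M-k}\ge\frac13\Big(\frac M{ki}\Big)^k\ge8\gamma.
\]
Hence the number of times $i$ at which $\xi_i=1$ or $\cE_i$ fails stochastically dominates $\mathrm{Bin}(n,8\gamma)$. It is less than $4\gamma n$ with probability at most $\ee^{-\gamma n}$.

Suppose that neither of these two unlikely events occurs. The first condition of $\cB$ implies every $\cE_i$, and hence $\sum_i\xi_i\ge4\gamma n$. At least $2\gamma n$ times are then flexible, so $\cB$ does not occur.
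\end{proof}

\section{Deterministic lemmas}\label{sec:lemmas}

We shall repeatedly enlarge a set whenever some vertex sends many edges into it. In a locally sparse $k$-graph such a process stops quickly.

\begin{lemma}\label{lm:grow}
Let $G$ be locally sparse, and let $z\ge0$ and $m\ge8\kappa>0$ satisfy $2z+\kappa\le n/d^{48k}$. Let $Z_1\subseteq\dots\subseteq Z_x$ be vertex sets with $|Z_j|\le z+\kappa j$ for all $j$. Suppose that there are distinct vertices $v_j\in Z_j$ such that $v_j$ lies in at least $m$ edges that contain another vertex of $Z_j$. Then $x\le8z/m$, and in particular $z+\kappa x\le2z$.
\end{lemma}

\begin{proof}
Otherwise consider $j=\lfloor8z/m\rfloor+1\le x$. Then $|Z_j|\le2z+\kappa$, so $Z_j$ is small. By~\eqref{eq:sparse},
\[
jm\le\sum_{e:\,|e\cap Z_j|\ge2}|e\cap Z_j|\le4|Z_j|\le4z+jm/2,
\]
which contradicts the choice of $j$.
\end{proof}

Next is the covering lemma. A \emph{star at $w$} is a set of $20k$ edges containing $w$.

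\begin{lemma}\label{lm:cover}
Let $G$ be locally sparse, let $F$ be a linear forest and let $W\subseteq V\setminus I(F)$. Suppose that for each $w\in W$ we are given a star of edges of $G$ that are free at $w$, and that the vertices of all these stars form a small set. Then there is a set $A$ of at most $|W|$ arcs, each lying in one of the stars, such that $F\cup A$ is a linear forest and $W\subseteq I(F\cup A)$.
\end{lemma}

\begin{proof}
Let $\Sigma_w$ be the vertex set of the star at $w$, so $|\Sigma_w|\le20k(k-1)+1$. Take a nonempty $W'\subseteq W$ and let $Z=\bigcup_{w\in W'}\Sigma_w$. By~\eqref{eq:sparse} for $W'$, the stars at $W'$ contain at least $(20k-2)|W'|$ distinct edges. By~\eqref{eq:sparse} for $Z$, it follows that $|Z|\ge(1-\eta)(k-1)(20k-2)|W'|$. Therefore
\[
\sum_{w\in W'}|\Sigma_w|-|Z|\le(2k+20\eta k^2)|W'|=\tfrac92k|W'|.
\]
So for some $w\in W'$, at most $9k$ vertices of $\Sigma_w$ belong to other stars at $W'$. Each of them, apart from $w$ itself, lies in at most two edges containing $w$. Hence the star at $w$ has an edge $h$ such that $h\setminus\{w\}$ avoids all the other stars at $W'$.

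Applying this repeatedly, we find an ordering $w_1,w_2,\dots$ of $W$ and edges $h_j$ in the star at $w_j$ such that $h_j\setminus\{w_j\}$ avoids $V(F)\cup h_1\cup\dots\cup h_{j-1}$. Go through $W$ in this order. If $w_j$ is not yet inner, add $h_j$ to the forest as an arc. We make $w_j$ its tail if $w_j$ is the last vertex of a path, its head if $w_j$ is the first vertex of a path, and its second entry otherwise. In each case we obtain a linear forest in which $w_j$ is inner.
\end{proof}

For the rest of this section fix $V'\subseteq V$ such that $|V'|/(k-1)$ is an integer and is at least~$3$. All arcs are taken inside $V'$, and Hamiltonian cycles span $V'$. The point of the next lemma is that a linear forest can be closed up using very little information about which ends belong to the same path.

\begin{lemma}\label{lm:close}
Let $P$ be a linear forest with $c\ge1$ paths, and suppose that $s:=|V'|/(k-1)-|P|\ge c$. Then there is a set $X$ of $s$ arcs such that $P\cup X$ is a Hamiltonian cycle. Moreover, $X$ is determined by a string of $s$ bits and three sets: the first vertices of $P$, the last vertices of $P$, and $V'\setminus V(P)$.
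\end{lemma}

\begin{proof}
There are $(k-1)s-c$ vertices in $V'\setminus V(P)$. Regard the smallest $s-c$ of them as trivial paths, and split the others, in increasing order, into $s$ tuples of length $k-2$. Let $x_1<\dots<x_s$ be the last vertices and $y_1<\dots<y_s$ the first vertices of the $s$ paths. Link $x_j$ to $y_j$ for every $j$. This arranges the paths into disjoint circuits.

For $j=1,\dots,s-1$ in turn, if $x_j$ and $x_{j+1}$ are on different circuits, swap the targets of their links, which merges these two circuits. At the end there is a single circuit. Replace the link from $x_j$ by an arc that has the $j$th tuple in the middle. The bits record which swaps were made.
\end{proof}

To ensure the condition $s\ge c$ later on, we keep a supply of known joints. Fix $S\subseteq V'$. A Hamiltonian cycle $C$ is \emph{admissible} for a linear forest $Q$ if $Q\subseteq C$ and every vertex of $S\setminus V(Q)$ is a joint of $C$. The next lemma forces a set $A$ of arcs into the cycle.

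\begin{lemma}\label{lm:insert}
Let $C$ be admissible for $Q$, where $Q$ is the disjoint union of $F$ and $X$. Let $A$ be a nonempty set of arcs, disjoint from $F$, such that $F\cup A$ is a linear forest. Suppose that $|S\setminus V(Q\cup A)|\ge2|A|$ and $|Q|+6k|A|<|C|$.

Let $U$ consist of the vertices of those paths of $F\cup A$ that contain an arc of $A$, together with the $2|A|$ smallest vertices of $S\setminus V(Q\cup A)$. Let $J$ be the set of arcs of $C\setminus F$ that meet $U$. Then $|J|\le6k|A|$, and there is a set $X^*$ of $|J|-|A|$ arcs, determined by $J$, $A$ and $|J|-|A|$ bits, such that
\[
C'=(C\setminus J)\cup A\cup X^*\quad\text{is admissible for}\quad Q'=F\cup A\cup(X\setminus J)\cup X^*.
\]
Furthermore, $C'\setminus Q'=C\setminus(Q\cup J)$ and $I(Q)\cup U\subseteq I(Q')$.
\end{lemma}

\begin{proof}
A vertex of $U\setminus I(F)$ lies in an arc of $A$, or is an end of one of the at most $|A|$ paths used to define $U$, or is one of the $2|A|$ vertices taken from $S$. Since the arcs of $C\setminus F$ avoid $I(F)$, we get $|J|\le2(k+4)|A|\le6k|A|$.

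Let $P=(C\setminus J)\cup A$. The paths of $F\cup A$ that contain an arc of $A$ meet no other arc of $P$, and the other arcs of $P$ form a proper subset of $C$. So $P$ is a linear forest. Deleting $J$ cuts $C$ into $|J|$ segments, each a path or a single joint, and the $2|A|$ vertices taken from $S$ are segments of the second kind. Hence $P$ has at most
\[
(|J|-2|A|)+|A|=|C|-|P|
\]
paths, and Lemma~\ref{lm:close} gives $X^*$. Every vertex outside $V(J)$ is inner in $C\setminus J$. For a vertex of $V(J)$, we can read from $J$ whether it is first, last or uncovered in $C\setminus J$. So $J$ and $A$ determine the three sets in Lemma~\ref{lm:close}.

Each vertex of $V(J)$ lies in an arc of $A\cup X^*$. Thus a vertex of $S\setminus V(Q')$ lies outside $V(Q\cup J)$, and it remains a joint. The formula for $C'\setminus Q'$ is immediate, and the last assertion follows from it and~\eqref{eq:inner}.
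\end{proof}

Finally we describe the exchange.

\begin{lemma}\label{lm:switch}
Let $C$ be admissible for $Q$, where $|Q|+k<|C|$, and let $f\in Q$. Let $e_1,\dots,e_k$ be distinct arcs of $C\setminus Q$, listed in the order in which they follow $f$ on $C$. Put $g_0=(e_1^1,e_2^2,\dots,e_k^k)$, and for $r\in[k]$ obtain $g_r$ from $e_r$ by changing its $r$th entry to $f^r$. Then
\[
C'=(C\setminus\{f,e_1,\dots,e_k\})\cup\{g_0,\dots,g_k\}
\]
is admissible for $Q'=(Q\setminus\{f\})\cup\{g_0,\dots,g_k\}$. Furthermore, $C'\setminus Q'=C\setminus(Q\cup\{e_1,\dots,e_k\})$ and $I(Q)\subseteq I(Q')$.
\end{lemma}

\begin{proof}
The vertices of $f,e_1,\dots,e_k$ that are not joints are merely redistributed among the middle positions of $g_0,\dots,g_k$. For $1<r<k$, the arc $g_r$ has the same tail and head as $e_r$.

Start at the tail of $f$ and follow $g_1$ to the head of $e_1$. Follow $C$ to the tail of $e_k$, using $g_r$ in place of $e_r$ on the way. Take $g_k$ to the head of $f$, and follow $C$ to the tail of $e_1$. Take $g_0$ to the head of $e_k$, and follow $C$ back to the tail of $f$. This shows that $C'$ is a Hamiltonian cycle with the same joints as $C$. As $V(Q)\subseteq V(Q')$, it is admissible. The formula for $C'\setminus Q'$ is clear, and~\eqref{eq:inner} gives the last assertion.
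\end{proof}

We call $(g_0,\dots,g_k)$ the \emph{exchange} of $f$ with $e_1,\dots,e_k$. Given $f$, it determines $e_1,\dots,e_k$.

\section{Proof of Theorem~\ref{main}}\label{sec:main}

We begin with the easier implication, from (i) to (ii). Assume that $G$ satisfies the conclusions of Lemmas~\ref{lm:sparse} and~\ref{lm:low}, and let $C$ be a Hamiltonian cycle of $(H\cup G)[V']$. Let $F$ initially consist of the arcs of $C$ that meet $L$. As long as some $v\in V'\setminus I(F)$ has fewer than $D$ free edges in $G[V']$, add to $F$ the arcs of $C$ that contain $v$. Such a vertex $v$ is not in $L$, so at least $2D$ of its edges contain another vertex of $Z=(V\setminus V')\cup V(F)$. Apply Lemma~\ref{lm:grow} with $z=|V\setminus V'|+2k|L|$, $\kappa=2k$ and $m=2D$. It shows that $|Z|\le2z\le n/d^a$ throughout. The final $F$ is the forest required in~(ii).

It remains to show that (ii) implies (i). Put
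\[
t=\lceil n/d^a\rceil,\qquad T=12kt,\qquad b=d^{1/(2k)},\qquad y=d^{3/4}.
\]
We generate $G$ from the following independent sets of arcs, which we call \emph{layers}:
\begin{itemize}
\item $(b/n^k)$-random sets $B_1,\dots,B_{2n}$;
\item $(y/n^k)$-random sets $Y_i$ for $n<i\le2n$;
\item $(y/n^{k-1})$-random sets $Y'_r$ for $r\in[k]$;
\item one further random set.
\end{itemize}
The edges of $G$ are the underlying sets of the arcs in the layers. Since $k!\,(2b+(k+1)y)/n^{k-1}<p$, the density of the last layer can be chosen so that $G$ is distributed as $\GG_d$. Let $\cG$ be the set of pairs consisting of an arc and the name of a layer that contains it. The possible pairs belong to $\cG$ independently, and
\begin{equation}\label{eq:size}
\EE|\cG|\le\binom nk\log\frac1{1-p}\le dn.
\end{equation}

By Lemmas~\ref{lm:sparse} and~\ref{lm:almost}, a.a.s.\ $G$ is locally sparse and $B_1\cup\dots\cup B_n$ contains a linear forest with at least $n/(k-1)-t$ arcs. Here we used that $\log(n/t)=O(\log d)$ is much smaller than $b$. In Steps~1--4 we fix an outcome with these two properties, together with $H$, $V'$ and a forest $F_0$ as in (ii), and argue deterministically.

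\medskip
\noindent\textit{Step 1. Build a cycle with few gaps.}
Write $F_0\setminus H$ for the set of arcs of $F_0$ that do not lie in $H$. Safety depends on $F_0$ only through $V(F_0)$ and $I(F_0)$. So we may assume that $F_0$ is the lexicographically first linear forest with its values of $F_0\setminus H$, $V(F_0)$ and $I(F_0)$. For each $v\in V'\setminus I(F_0)$ fix a list $\cL(v)$ of $D$ edges of $G[V']$ that are free at $v$ with respect to $F_0$.

The long forest in $B_1\cup\dots\cup B_n$ has at most $(k-1)t$ paths. Delete its at most $4t$ arcs that meet $(V\setminus V')\cup V(F_0)$, and add $F_0$. The result has at most $3kt$ paths and at least $|V'|/(k-1)-5t$ arcs. Repeatedly delete the first arc of a path outside $F_0$, until exactly $|V'|/(k-1)-3kt$ arcs remain. Lemma~\ref{lm:close} now gives a set $X_0$ of $3kt=T/4$ arcs that closes this forest into a Hamiltonian cycle on $V'$. Let $S$ be a set of $20k^3T$ joints of this cycle. Admissibility will refer to this set $S$.

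\medskip
\noindent\textit{Step 2. Remove the gaps.}
We run a procedure at times $i=n+1,\dots,2n$. Its \emph{state} is a triple $(F,X,Z)$, initially $(F_0,X_0,V(F_0))$. Here $F$ and $X$ are disjoint sets of arcs, $Q=F\cup X$ is a linear forest, and $Z\subseteq V'$. The arcs of $X$ are the \emph{gaps}. The sets $F$ and $Z$ only grow. Call an edge $e\in\cL(v)$ \emph{available at $v$} if $e\cap Z\subseteq\{v\}$. At the beginning of time $i$ the following will hold.
\begin{enumerate}
\item[(P1)] Some cycle $C$ is admissible for $Q$ and satisfies $C\setminus Q\subseteq B_{<i}$.
\item[(P2)] $F$ lies in $H\cup G$, and $V(F)\subseteq Z$.
\item[(P3)] At least $D/2$ edges are available at each $v\in V'\setminus I(F)$.
\end{enumerate}
These properties hold initially. If $X$ becomes empty, we stop, and (P1) and (P2) give~(i). Let
\[
\cC(Q)=\{C\setminus Q: C\text{ is admissible for }Q\}.
\]
If $\cC(Q)$ is not flexible at time $i$, we do nothing. Otherwise we make a \emph{move}, which has three parts.

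\smallskip
(a) Let $f$ be the lexicographically first gap. Let $\cT_i$ be the set of all exchanges of $f$ with $e_1,\dots,e_k$, where $C$ and $e_1,\dots,e_k$ range over the choices in Lemma~\ref{lm:switch} that satisfy $C\setminus Q\subseteq B_{<i}\cup\{e_1,\dots,e_k\}$. By flexibility,
\begin{equation}\label{eq:many}
|\cT_i|\ge\gamma(n^k/b)^k=\gamma d^{-1/2}n^{k^2}.
\end{equation}
The move \emph{succeeds} if some $(g_0,\dots,g_k)\in\cT_i$ belongs to $Y_i\times Y'_1\times\dots\times Y'_k$. In this case we choose one such exchange, delete $f$ from $X$, add $g_0,\dots,g_k$ to $F$, and add their vertices to $Z$. By Lemma~\ref{lm:switch}, property (P1) is preserved. Otherwise the move \emph{fails}, and nothing is changed in this part.

\smallskip
(b) By (P3) and the bound on codegrees, at least $D/2-2k(k+1)\ge20k$ edges are now available at each $w\in V'\setminus I(F)$. The lexicographically first $20k$ of them form the star at $w$, which stays fixed during this move. To \emph{select} $w$ means to add all vertices of its star to $Z$.

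If the move has failed, select the $k$ vertices of $f$; none of them is in $I(F)$. Then, in either case, as long as some unselected vertex of $V'\setminus I(F)$ has fewer than $D/2$ available edges, select the smallest such vertex and call it \emph{endangered}. Let $W$ be the set of vertices selected in this move. Let $A$ be the lexicographically first set of arcs that satisfies the conclusion of Lemma~\ref{lm:cover} for $F$, $W$ and these stars.

\smallskip
(c) If $A\ne\emptyset$, take a cycle $C$ as in (P1) and apply Lemma~\ref{lm:insert}. We say that the arcs of $J\setminus Q$ are \emph{evicted}; note that they lie in $B_{<i}$. Replace $F$ by $F\cup A$ and $X$ by $(X\setminus J)\cup X^*$.

\smallskip
Properties (P1) and (P2) hold after the move. So does (P3), because all selected vertices now belong to $I(F)$. We stop after $T$ moves or after time $2n$, whichever comes first. The run is \emph{lost} if a gap remains at that point.

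\medskip
\noindent\textit{Step 3. Bound the sizes.}
The following bounds hold for every initial part of the run, so they also show inductively that the lemmas used in Step~2 are applicable.

No vertex is selected twice, and a star has at most $20k^2$ vertices. The set $V(F_0)$, the successful exchanges and the stars at the vertices of failed gaps contribute at most $z=21k^3T$ vertices to $Z$. An endangered vertex lies in more than $D/2$ edges that contain another vertex of $Z$. By Lemma~\ref{lm:grow} with $\kappa=20k^2$ and $m=D/2$, the number of endangered vertices is at most
\[
336k^3T/D\le T/(24k),
\]
and $|Z|\le2z$. In particular $Z$ is small, as Lemma~\ref{lm:cover} requires.

It follows that at most $2kT$ vertices are ever selected, and that the sets $A$ have total size at most $2kT$. Part (a) increases $|Q|$ by at most $k$, and part (c) by at most $6k|A|$. Therefore $|Q|\le13k^2T$ throughout, and $|V(Q\cup A)|+2|A|\le|S|$. Since $T=O(n/d^a)$, the size conditions of Lemmas~\ref{lm:insert} and~\ref{lm:switch} hold.

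Suppose that the run makes $T$ moves, of which $\varphi$ fail. Counting the gaps at the end gives
\[
0\le\frac T4-(T-\varphi)+6k\Big(k\varphi+\frac T{24k}\Big),\qquad\text{so}\qquad\varphi\ge\frac T{14k^2}.
\]
After a failed move, all vertices of its gap belong to $I(F)$, so they lie in no later gap. Thus every lost run is of one of the following two types.
\begin{enumerate}
\item[(I)] It reaches the end of time $2n$ with fewer than $T$ moves.
\item[(II)] It has at least $T/(14k^2)$ failed moves, whose gaps are pairwise vertex-disjoint.
\end{enumerate}

\medskip
\noindent\textit{Step 4. Record the run.}
We cannot afford to list the arcs of a run in the order in which they are used, since this would take about $T\log n$ bits. We record unordered sets instead, and recover the order from them. The \emph{record} of a run consists of the following data.
\begin{enumerate}
\item[(R1)] The $k$-graph $H$; the sets $V\setminus V'$, $V(F_0)$, $I(F_0)$ and $S$; the three vertex sets used to obtain $X_0$ from Lemma~\ref{lm:close}; and the set $W^*$ of all selected vertices.
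\item[(R2)] The set of times of successful moves and the set of times of failed moves.
\item[(R3)] The concatenation of the bit strings used for $X_0$ and for the sets $X^*$.
\item[(R4)] The set $F_0\setminus H$; the set $R$ of all evicted arcs; the set $\Gamma$ of all arcs $g_1,\dots,g_k$ of successful moves; the set of pairs $(g_0,i)$ of successful moves; and the set of pairs $(w,e)$ with $w\in W^*$ and $e\in\cL(w)$.
\end{enumerate}

We claim that the record determines the state at every time, without any further knowledge of the layers. By Step~1, it determines the initial state. Suppose that the state at the beginning of time $i$ is known. From (R2) we learn whether there is a move and whether it succeeds.

In a successful move, $f$ is determined by $X$, and $g_0$ is recorded with its time. For $r\in[k]$, the arc $g_r$ is the only arc of $\Gamma$ whose $r$th entry is $f^r$, because $\Gamma$ is contained in a linear forest.

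Part (b) can be simulated by examining only the vertices of $W^*$, whose lists are known. Indeed, if any vertex qualifies as endangered, then the smallest one is selected and so belongs to $W^*$. This determines $W$, the stars at $W$, the new set $Z$ and the set $A$.

In part (c) we therefore know the set $U$ of Lemma~\ref{lm:insert}, and $J\cap Q$ is the set of gaps that meet $U$. Moreover,
\begin{equation}\label{eq:J}
J\setminus Q=\{e\in R: e\text{ meets }U\text{ and avoids }I(Q)\}.
\end{equation}
To see this, recall from Lemmas~\ref{lm:insert} and~\ref{lm:switch} that $I(Q)$ only grows, and that it contains $U$ after the move. An arc evicted in an earlier move meets the set $U$ of that move, so it meets the current set $I(Q)$. An arc evicted in a later move avoids the set $I(Q)$ of that move by~\eqref{eq:inner}, so it avoids the current set $U$. The arcs evicted now satisfy both conditions. This proves~\eqref{eq:J}. Hence we know $J$, and (R3) gives $X^*$. The claim follows.

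For each member of the five sets in (R4), the underlying $k$-set is an edge of $G$. Choose an element of $\cG$ with this underlying $k$-set; for a pair $(g_0,i)$, choose $g_0$ in the layer $Y_i$. The chosen elements form the \emph{witness} $E\subseteq\cG$ of the run. By Step~3, $|E|=O(T)$.

Given $E$, there are $2^{O(T)}$ possibilities for (R4). The string in (R3) has length $O(T)$. Apart from $H$, the data in (R1) and (R2) consist of a bounded number of subsets, each of size $O(T)$, of $n$-element sets. Since $n/T\le d^a$ and $|\cH|\le\ee^T$, each witness occurs with at most $\exp(O(T\log d))$ records, taken over all outcomes and all runs.

\medskip
\noindent\textit{Step 5. Take the union bound.}
Fix a record and a witness $E$ that belong to some lost run for some outcome. By Step~4, the record specifies $V'$, $S$ and a deterministic sequence of states. Let $Q_i$ be the forest at the beginning of time $i$, and let $f_i$ be its first gap. We bound the probability, conditional on $E\subseteq\cG$ and on nothing else, that there is a lost run with this record.

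Suppose first that the type is (I). A run with this record satisfies (P1) at all times, and it moves at every flexible time. As $T\le\gamma n$, the event $\cB$ of Lemma~\ref{lm:flex} then occurs for the fixed families $\cC_i=\cC(Q_i)$. Their members have size $|V'|/(k-1)-|Q_i|$, which lies between $n/(2k)$ and $n$, and $E$ involves at most $n/(4k)$ arcs. So the conditional probability is at most $2\ee^{-\gamma n/3}$.

Suppose next that the type is (II), and condition in addition on $B_1,\dots,B_{2n}$. This determines $\cT_i$ for each recorded time $i$ of failure. We may assume that~\eqref{eq:many} holds at all these times, since otherwise there is no run with this record. We need to bound the probability that
\begin{equation}\label{eq:miss}
\cT_i\cap(Y_i\times Y'_1\times\dots\times Y'_k)=\emptyset
\end{equation}
for all of them. This event is decreasing in the remaining layers, so dropping the condition that these layers contain their part of $E$ can only make it more likely.

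Let $\Omega_0=V^k$ and $\Omega_r=\{x\in V^k:x^r=f_i^r\}$ for $r\in[k]$. By~\eqref{eq:many}, the set $\cT_i$ has density at least $\rho=\gamma d^{-1/2}$ in $\Omega_0\times\dots\times\Omega_k$. For at least $\rho|\Omega_0|/2$ values of $g_0$, all of them arcs, the corresponding section of $\cT_i$ has density at least $\rho/2$. The layer $Y_i$ misses all these values with probability at most $\ee^{-y\rho/2}$. If it contains one, we pass to that section and repeat the argument with $Y'_1$, which contains each arc of $\Omega_1$ with probability $y/|\Omega_1|$, and so on. Thus~\eqref{eq:miss} has probability at most
\[
(k+1)\exp(-y\rho/2^k)\le\exp(-d^{1/5}).
\]
The event~\eqref{eq:miss} depends only on $Y_i$ and on the sets $Y'_r\cap\Omega_r$. Since the failed gaps are vertex-disjoint, these events are independent for different times of failure. So the conditional probability is at most $\exp(-d^{1/5}T/(14k^2))$.

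Finally, by~\eqref{eq:size}, the sum of $\PP(E\subseteq\cG)$ over all possible witnesses is at most
\[
\sum_{s\le O(T)}\frac{(dn)^s}{s!}\le\exp(O(T\log d)).
\]
Together with the count of records in Step~4, this shows that the probability that some run is lost is at most
\[
\exp(O(T\log d))\Big(2\ee^{-\gamma n/3}+\exp\big(-d^{1/5}T/(14k^2)\big)\Big).
\]
This is $o(1)$, because $T=O(n/d^a)$, $d\ge d_0$ and $T\to\infty$. Hence a.a.s., for all $H$ and $V'$ that satisfy (ii), the procedure removes every gap and (i) holds. \qed

\section{Proofs of Theorems~\ref{thm:hit}, \ref{thm:pert} and~\ref{thm:long}}\label{sec:cor}

Let $G=\GG_d\subseteq G^+$ and $L$, $L_0$, $L_1$ be as in Section~\ref{sec:random}. In each proof we use that a.a.s.\ the conclusions of Lemmas~\ref{lm:sparse} and~\ref{lm:low} and of Theorem~\ref{main} hold.

All three proofs start from the same construction. For some of the vertices $v\in L\setminus L_1$, choose an edge $e_v\ni v$ of $G^+$ and order it so that $v$ is its second entry. These edges are pairwise disjoint, and $e_v\cap L=\{v\}$. They form a linear forest $F_1$ in which each of the chosen vertices $v$ is inner. For any vertex $u$, the edges of $G$ at $u$ meet at most one of the edges $e_v$, as otherwise two chosen vertices would be within distance $4$. By the bound on codegrees,
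\begin{equation}\label{eq:few}
\text{at most $2k$ edges of $G$ at $u$ contain a vertex of }V(F_1)\setminus\{u\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Take $d=0.9\log n$, and generate the process by adding the $k$-sets in increasing order of their labels. Let $G^*$ be its first $k$-graph without isolated vertices. A.a.s.\ $G$ has an isolated vertex and $G^+$ has none, so $G\subseteq G^*\subseteq G^+$. By Lemma~\ref{lm:low}, $|L|\le n^{0.19}$ and $L_1=\emptyset$.

Form $F_1$ by choosing an edge $e_v$ of $G^*$ for every $v\in L$. By~\eqref{eq:few}, this forest is $D$-safe in $G$, and it has at most $n/d^a$ vertices. Let $\cH$ be the family of all $k$-graphs on $V$ with at most $\sqrt n$ edges, so that $|\cH|\le\exp(n/d^a)$. Apply Theorem~\ref{main} with $V'=V$ and with $H$ the $k$-graph underlying $F_1$. We conclude that $H\cup G\subseteq G^*$ is loose Hamiltonian.
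\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pert}]
Choose $c\ge d_0$ with $\ee^c>12k^3$. By monotonicity we may assume that $d=\log(1/\alpha)+c$, so $d_0\le d\le\log^2n$. Since $\ee^{-d}n=\ee^{-c}\alpha n\to\infty$, a.a.s.\ $|L_0\cup L_1|\le3\ee^{-d}n$.

Let $r=\lceil\alpha n/k^2\rceil$. Two vertices lie in at most $\frac{k-1}{n-1}\binom{n-1}{k-1}$ common edges of $H$. So, before exposing $G$, we can greedily fix for each vertex $u$ a family of $r$ pairwise disjoint $(k-1)$-sets that form edges of $H$ with $u$.

Form $F_1$ by choosing a uniformly random edge $e_v$ of $G$ at every $v\in L\setminus(L_0\cup L_1)$. By symmetry, $V(F_1)$ is a uniformly random subset of $V$ once its size is given, and a.a.s.\ this size is at most $k\ee^{-0.9d}n$. Given such a size, the probability that $V(F_1)$ meets at least half of the $r$ sets fixed for $u$ is at most
\[
2^r(k^2\ee^{-0.9d})^{r/2}\le\ee^{-dr/3}=o(1/n).
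\]
The last estimate holds because $r\to\infty$, and because $d\ge\frac12\log n$ or $r\ge\sqrt n/k^2$. Hence a.a.s., for every $u$, at least $r/2$ of its sets avoid $V(F_1)$.

Start with $F=F_1$ and $Z=\emptyset$. As long as some $u\notin I(F)$ has fewer than $D$ free edges in $G$, take an edge of $H$ at $u$ whose other vertices avoid $V(F)$. Add it to $F$, ordered so that $u$ becomes inner, and add its vertices to $Z$. Such an edge exists as long as $|Z|<r/2$.

Each vertex $u$ treated in this way lies in $L_0\cup L_1$ or outside $L$. In the latter case, by~\eqref{eq:few}, at least $D$ of its edges in $G$ contain another vertex of $Z$. Apply Lemma~\ref{lm:grow} with $z=3k\ee^{-d}n$, $\kappa=k$ and $m=D$. It shows that throughout the process
\[
|Z|\le2z=6k\ee^{-c}\alpha n<r/2.
\]
So the process ends with a linear forest in $H\cup G$ that is $D$-safe in $G$ and has at most $k|L|+2z\le n/d^a$ vertices. Theorem~\ref{main}, with $\cH=\{H\}$ and $V'=V$, completes the proof.
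\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Form $F_1$ by choosing an edge $e_v$ of $G$ at every $v\in L\setminus(L_0\cup L_1)$. Start with $F=F_1$, $V'=V\setminus(L_0\cup L_1)$ and $Z=L_1$. As long as some $u\in V'\setminus I(F)$ has fewer than $D+2k$ free edges in $G[V']$, move $u$ from $V'$ to $Z$. If $u$ lies in an arc of $F$, also delete this arc and move all its vertices from $V'$ to $Z$.

At every stage $L\cap V'\subseteq I(F)$, so $u\notin L$. By~\eqref{eq:few}, at least $2D-4k\ge D$ edges at $u$ contain another vertex of $Z$. Lemma~\ref{lm:grow}, with $z=|L_1|$, $\kappa=k$ and $m=D$, gives $|Z|\le2|L_1|\le2\ee^{-1.8d}n$ at the end.

Now delete from $V'$ at most $k-2$ vertices outside $V(F)$, so that $k-1$ divides $|V'|$. Each remaining vertex loses at most $2k$ free edges, so $F$ is $D$-safe in $G[V']$. The size conditions of Theorem~\ref{main} hold by Lemma~\ref{lm:low}. Applying that theorem with the empty host, we find a loose cycle of $G$ with vertex set $V'$. It misses at most $|Z|+k-2$ non-isolated vertices.
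\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{First occurrence of Hamilton cycles in random graphs}, Ann. Discrete Math. \textbf{27} (1985), 173--178.

\bibitem{AF} M. Anastos and A. Frieze, \emph{A scaling limit for the length of the longest cycle in a sparse random graph}, J. Combin. Theory Ser. B \textbf{148} (2021), 184--208.

\bibitem{BFM} T. Bohman, A. Frieze and R. Martin, \emph{How many random edges make a dense graph Hamiltonian?}, Random Structures Algorithms \textbf{22} (2003), 33--42.

\bibitem{Bol} B. Bollob\'as, \emph{The evolution of sparse graphs}, Graph Theory and Combinatorics (Cambridge, 1983), Academic Press, 1984, 35--57.

\bibitem{CKZ} O. Cooley, M. Kang and J. Zalla, \emph{Loose cores and cycles in random hypergraphs}, Electron. J. Combin. \textbf{29} (2022), no.~4.

\bibitem{DF} A. Dudek and A. Frieze, \emph{Loose Hamilton cycles in random uniform hypergraphs}, Electron. J. Combin. \textbf{18} (2011), Paper 48.

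\bibitem{DFLS} A. Dudek, A. Frieze, P.-S. Loh and S. Speiss, \emph{Optimal divisibility conditions for loose Hamilton cycles in random hypergraphs}, Electron. J. Combin. \textbf{19} (2012), Paper 44.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. \textbf{194} (2021), 475--495.

\bibitem{Fr86} A. Frieze, \emph{On large matchings and cycles in sparse random graphs}, Discrete Math. \textbf{59} (1986), 243--256.

\bibitem{Fr10} A. Frieze, \emph{Loose Hamilton cycles in random 3-uniform hypergraphs}, Electron. J. Combin. \textbf{17} (2010), Note 28.

\bibitem{FP} A. Frieze and X. P\'erez-Gim\'enez, \emph{The threshold for loose Hamilton cycles in random hypergraphs}, arXiv:2503.05121.

\bibitem{HMMMP} M. Hahn-Klimroth, G. S. Maesaka, Y. Mogge, S. Mohr and O. Parczyk, \emph{Random perturbation of sparse graphs}, Electron. J. Combin. \textbf{28} (2021), Paper 2.26.

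\bibitem{HPS} H. H\`an, Y. Person and M. Schacht, \emph{On perfect matchings in uniform hypergraphs with large minimum vertex degree}, SIAM J. Discrete Math. \textbf{23} (2009), 732--748.

\bibitem{HZ} J. Han and Y. Zhao, \emph{Hamiltonicity in randomly perturbed hypergraphs}, J. Combin. Theory Ser. B \textbf{144} (2020), 14--31.

\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, \emph{Factors in random graphs}, Random Structures Algorithms \textbf{33} (2008), 1--28.

\bibitem{Kahn1} J. Kahn, \emph{Asymptotics for Shamir's problem}, Adv. Math. \textbf{422} (2023), 109019.

\bibitem{Kahn2} J. Kahn, \emph{Hitting times for Shamir's problem}, Trans. Amer. Math. Soc. \textbf{375} (2022), 627--668.

\bibitem{KKS} M. Krivelevich, M. Kwan and B. Sudakov, \emph{Cycles and matchings in randomly perturbed digraphs and hypergraphs}, Combin. Probab. Comput. \textbf{25} (2016), 909--927.

\bibitem{LL} J. Le\'on and X. Liu, \emph{Hitting time for loose Hamilton cycles in the random hypergraph process}, arXiv:2610.29894.

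\bibitem{MY} G. Ma and Z. Yan, \emph{Sharp threshold for Hamilton cycles in randomly perturbed sparse graphs}, arXiv:2605.29553.

\bibitem{MM} A. McDowell and R. Mycroft, \emph{Hamilton $\ell$-cycles in randomly perturbed hypergraphs}, Electron. J. Combin. \textbf{25} (2018), Paper 4.36.

\bibitem{MT} R. A. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM \textbf{57} (2010), Article 11.

\bibitem{NS} B. Narayanan and M. Schacht, \emph{Sharp thresholds for nonlinear Hamiltonian cycles in hypergraphs}, Random Structures Algorithms \textbf{57} (2020), 244--255.

\bibitem{PP} J. Park and H. T. Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer. Math. Soc. \textbf{37} (2024), 235--243.

\end{thebibliography}
\end{document}
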